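\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Pj}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\Orb}{\mathcal O}
\newcommand{\dd}[1]{\frac{\partial}{\partial #1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title{Polynomial vector fields with all orbits dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge 2$ we exhibit a quadratic vector field on $\C^n$, without zeros, such that every complex orbit is dense in the Euclidean topology. The degree is optimal. We also show that $\C^2\times X$ carries an algebraic vector field with the same property for every connected smooth affine variety $X$. All these vector fields are ergodic with respect to the Lebesgue measure.
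\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the following question: is there a polynomial vector field on $\C^n$, $n\ge2$, all of whose orbits are dense? Orbits are taken in complex time, and density refers to the Euclidean topology. We call such a vector field \emph{minimal}. A zero is an orbit, so a minimal vector field vanishes nowhere.

\subsection{Dense leaves in the presence of singularities}
The study of dense solutions of polynomial differential equations goes back to Khudai-Verenov \cite{KV}, who proved that the non-constant orbits of a generic polynomial vector field of degree at least two on $\C^2$ are dense. Il'yashenko \cite{Il} established ergodicity and topological rigidity. The genericity assumptions were weakened by Shcherbakov \cite{Sh} and Nakai \cite{Na}; see also \cite{Ce}.

On projective spaces, Mjuller \cite{Mj} and Loray and Rebelo \cite{LR} produced open sets of foliations by curves with dense leaves. The latter work covers $\Pj^n$ for every $n \ge 2$ and every degree at least two. We refer to \cite{FS,DS} for surveys and open problems.

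These results concern generic or stable families of foliations. Their general members have singular points in every affine chart, and the density statements hold only after these points are discarded.

\subsection{Zariski dense orbits}
For the Zariski topology the question has a well-known positive answer. The vector fields having all orbits Zariski dense are the simple derivations of $\C[x_1,\dots,x_n]$, and there are many examples, see \cite{Jo,No}. Zariski density says little about the dynamics. For instance, the orbits of the simple derivation $\dd x+(1+xy)\dd y$ are graphs of entire functions, and hence are closed.

\subsection{Minimal vector fields on affine spaces}
To the best of our knowledge, no minimal polynomial vector field on $\C^n$ was known for any $n\ge 2$. Our first result provides explicit examples in all these dimensions. A vector field is \emph{ergodic} if every measurable union of orbits has zero or full Lebesgue measure.

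\begin{THM}\label{T:A}
Let $n\ge2$ and let $0<\theta_1<\dots<\theta_{n-2}<1/2$. The vector field
\[
 y\dd x+(1+xy+y^2)\dd y+\sum_{j=1}^{n-2}(1+\theta_j\, y z_j)\dd{z_j}
\]
on $\C^n$ has no zeros, is minimal, and is ergodic.
\end{THM}

One can take the $\theta_j$ rational, and the example is then defined over $\mathbb Q$. The degree cannot be lowered. Indeed, if the affine vector field $z\mapsto Az+b$ has no zeros, then there is a linear form $\ell$ with $\ell\circ A=0$ and $\ell(b)=1$, and every orbit is the graph of an entire function of $\ell$.

\subsection{Other affine varieties}
A smooth affine variety need not carry a vector field without zeros. Our second result shows that, after multiplication by a plane, there is no obstruction to minimality at all.

\begin{THM}\label{T:B}
Let $X$ be a connected smooth complex affine variety. There is an algebraic vector field on $\C^2\times X$ which has no zeros, is minimal, and is ergodic.
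\end{THM}

Nothing is assumed about the geometry of $X$. It may be of general type or Kobayashi hyperbolic, in which case the flows of its non-zero algebraic vector fields are incomplete.

\begin{COR}\label{C:C}
Let $n\ge 2$.
\begin{enumerate}
\item For every $1\le r<n$ there is an algebraic foliation of dimension $r$ on $\C^n$, without singularities, with all leaves dense.
\item Every connected variety which admits an \'etale morphism to $\C^n$ carries a minimal algebraic vector field. This applies to $(\C^*)^n$ and to $\mathrm{GL}_n(\C)$.
\end{enumerate}
\end{COR}

Both theorems are proved in two steps. The first is to show that every orbit, without exception, reaches a region near infinity where the holonomy can be computed. The second is to show that invariant sets are trivial in that region. There the holonomy is parabolic, and we produce flows in its closure by conjugating with high iterates of a parabolic map. This device is due to Shcherbakov \cite{Sh} and Nakai \cite{Na} in one variable. Flows in the closure of a holonomy pseudo-group are also the main tool of \cite{LR} in several variables. We prove directly what we need from these methods.

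\subsection{Organization of the paper}
Section \ref{S:prelim} collects general lemmas. Section \ref{S:quad} studies the quadratic vector field of Theorem \ref{T:A}. Section \ref{S:prod} constructs and studies the vector field of Theorem \ref{T:B}. Section \ref{S:proofs} assembles the proofs and ends with two open problems.

\section{Invariant sets and holonomy}\label{S:prelim}

\subsection{Invariant sets}
We treat minimality and ergodicity at the same time. Throughout, $Z$ denotes a subset of a complex manifold which is either closed (the \emph{closed case}) or Lebesgue measurable (the \emph{measurable case}).

We say that $Z$ is \emph{trivial} on an open set $U$ if $Z\cap U$ is empty or equal to $U$. A map $h$ defined on $U$ \emph{preserves} $Z$ if $h(Z\cap U)\subset Z$. In the measurable case both conditions are understood up to sets of measure zero. A set which is trivial near every point of a connected manifold is trivial on that manifold.

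\begin{lemma}\label{L:limit}
Let $U$ be an open subset of a complex manifold $M$, and let $h_k,h:U\to M$ be injective holomorphic maps with $h_k\to h$ locally uniformly. If every $h_k$ preserves $Z$, then so does $h$.
\end{lemma}
\begin{proof}
The closed case is clear. In the measurable case, the Jacobians of the $h_k$ are locally bounded from below, uniformly in $k$. Approximating the indicator function $1_Z$ in $L^1_{\rm loc}$ by continuous functions, we deduce that $1_Z\circ h_k\to 1_Z\circ h$ in $L^1_{\rm loc}$. The inequality $1_Z\le 1_Z\circ h_k$ passes to the limit.
\end{proof}

\begin{lemma}\label{L:flows}
Let $U$ be a connected open set. Suppose that $Z$ is preserved by the local flows of a family of smooth real vector fields which span the real tangent space at every point of $U$. Then $Z$ is trivial on $U$.
\end{lemma}
\begin{proof}
Compositions of these flows send a given point onto a neighborhood of it. So in the closed case $Z\cap U$ is also open. In the measurable case, the derivatives of $1_Z$ along the vector fields vanish as distributions, so $d1_Z=0$ on $U$.
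\end{proof}

A set is \emph{invariant} by a holomorphic vector field if it is a union of orbits. In a flow box, an invariant set is the product of a disc and its trace on a transversal. The traces on transversals are preserved by the holonomy maps and by their inverses.

\begin{lemma}\label{L:global}
Let $Z$ be invariant by a holomorphic vector field without zeros on a connected manifold $M$. Suppose that every orbit meets a transversal at a point near which the trace of $Z$ is trivial. Then $Z$ is trivial on $M$.
\end{lemma}
\begin{proof}
The set of points of $M$ near which $Z$ is trivial is invariant under the local flow. By assumption it meets every orbit, so it is all of $M$.
\end{proof}

\subsection{Lifting paths}
The next lemma is a form of Painlev\'e's theorem on movable singularities \cite{Pa}.

\begin{lemma}\label{L:lift}
Let $B$ be a connected Riemann surface, $Y$ a compact complex manifold, and $\mathcal F$ a foliation by curves on $B\times Y$ without singularities. Suppose that the projection $\pi:B\times Y\to B$ is non-constant on every leaf. Then every $b\in B$ lies in a disc $\Delta$ such that, for every leaf $L$, every connected component of $L\cap\pi^{-1}(\Delta)$ is a finite branched covering of $\Delta$.

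Consequently, every piecewise analytic path in $B$ lifts to $L$ from any point above its origin. Moreover, the number of points in a fiber of $L\to B$, counted with multiplicity and possibly infinite, is constant.
\end{lemma}
\begin{proof}
Let $q\in\{b\}\times Y$, and take coordinates $(t,c)$ at $q$ in which the leaves are given by $c=\text{const}$. The map $(\pi,c)$ is finite at $q$. It therefore sends a neighborhood $N_q$ of $q$ properly, with finite fibers, onto the product of a disc $\Delta_q$ and a ball.

Cover $\{b\}\times Y$ by finitely many of the $N_q$. Choose $\Delta$ inside the corresponding $\Delta_q$, and so small that these $N_q$ cover $\Delta\times Y$. A connected component $P$ of $N_q\cap\{c=\text{const}\}\cap\pi^{-1}(\Delta)$ is a finite branched covering of $\Delta$. If $L$ is the leaf containing $P$, then $P$ is open in $L\cap\pi^{-1}(\Delta)$, and it is closed there by properness. The lemma follows.
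\end{proof}

\subsection{Fatou coordinates}
Write $H_C=\{T\in\C \mid \re T>C\}$. We need the classical Fatou coordinate \cite[\S10]{Mi} in the presence of additional variables.

\begin{lemma}\label{L:fatou}
Let $X\subset\C^\nu$ be a closed complex submanifold, possibly a point. Let $U\Subset U'\Subset X$ be open sets and let $\kappa>0$. Let $f:H_C\times U'\to\C\times X$ be a holomorphic map such that
\[
 f(T,\xi)=(T+1,\xi)+O(|T|^{-1-\kappa}).
\]
For $C'$ large there is an injective holomorphic map $\Psi:H_{C'}\times U\to H_C\times U'$ with $f(\Psi(T,\xi))=\Psi(T+1,\xi)$, such that $\Psi-\mathrm{id}$ and its first derivatives are $O(|T|^{-\kappa})$. For every compact $K\subset U$, the image of $\Psi$ contains $H_{C''}\times K$ for some $C''$.
\end{lemma}
\begin{proof}
For $\re T\ge1$ we have $\sum_{k\ge0}|T+k|^{-1-\kappa}=O(|T|^{-\kappa})$. Take $U\Subset U''\Subset U'$ and $C_1$ large. By induction all the iterates of $f$ are defined on $H_{C_1}\times U''$, and $f^k-(k,0)$ converges there to a holomorphic map
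\[
\Phi=\mathrm{id}+O(|T|^{-\kappa}),\qquad \Phi\circ f=\Phi+(1,0).
\]
After shrinking the domain slightly, Cauchy's estimates on charts of a fixed size give the same bound for the derivatives of $\Phi-\mathrm{id}$.

Increase $C_1$. Two points with the same image are then close, so they lie in one chart and must coincide. By the inverse function theorem, the image of $\Phi$ contains $H_{C'}\times U$ for $C'$ large. Set $\Psi=\Phi^{-1}$. The last assertion holds because $\Phi(H_{C''}\times K)\subset H_{C'}\times U$ for $C''$ large.
\end{proof}

\section{A quadratic vector field}\label{S:quad}

In this section $v$ is the vector field of Theorem \ref{T:A}, and $m=n-2$. It projects to the vector field
\[
 v_0=y\dd x+(1+xy+y^2)\dd y
\]
on $\C^2$, which has no zeros. The equations for the $z_j$ are linear, so every orbit of $v$ projects onto an orbit of $v_0$.

\subsection{Setup}
Along the orbits of $v_0$ we have
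\begin{equation}\label{E:abel}
 \frac{dy}{dx}=\frac1y+x+y .
\end{equation}
In terms of $\eta=y/x$ this equation reads
\begin{equation}\label{E:eta}
 \frac{dx}{d\eta}=\Big(1+\eta-\frac{\eta}{x}+\frac1{x^2\eta}\Big)^{-1}.
\end{equation}
Set $\Sigma=\C\setminus\{0,-1\}$ and let $\gamma$ be a path in $\Sigma$. If the initial value $x$ is large, then the solution of \eqref{E:eta} exists along $\gamma$ and its final value is
\begin{equation}\label{E:transport}
 x+\int_\gamma\frac{d\eta}{1+\eta}+O(1/x).
\end{equation}
This is uniform over paths of bounded length in a compact subset of $\Sigma$.

\subsection{Behavior of the orbits at infinity}

\begin{prop}\label{P:reachA}
Every orbit $L$ of $v_0$ contains points with $\eta=-1/2$ and $|x|$ arbitrarily large.
\end{prop}
\begin{proof}
In the coordinate $u=1/y$, Equation \eqref{E:abel} becomes $du/dx=-u(1+xu+u^2)$. Thus $v_0$ defines a foliation without singularities on $\C\times\Pj^1$, having $\{y=\infty\}$ as a leaf. The function $x$ is non-constant on every leaf, so Lemma \ref{L:lift} applies to $x:L\to\C$. This map ramifies exactly where $y=0$.

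Suppose that the statement is false. By \eqref{E:transport} there is $R\ge200$ such that every point of $L\cap\{|x|>R\}$ satisfies one of the inequalities
\[
 |\eta|>10,\qquad |\eta+1|<\tfrac1{10},\qquad |\eta|<\tfrac1{10}.
\]
On each connected component of $L\cap\{|x|>R\}$ the same inequality holds throughout. We examine the three types in turn.

\emph{First type.} Here $\frac1y\frac{dy}{dx}=1+1/\eta+1/y^2$ has real part at least $1/2$. Along a lift of the negative real axis, $y\to0$ as $x\to-\infty$. This contradicts $|\eta|>10$, so there is no component of this type.

\emph{Second type.} Any two solutions of \eqref{E:abel} satisfy
\begin{equation}\label{E:diff}
 \frac{d}{dx}(y_1-y_2)=(y_1-y_2)\Big(1-\frac1{y_1y_2}\Big).
\end{equation}
Take two solutions of the second type along the positive real axis. Their difference is $O(x)$. By \eqref{E:diff} it grows exponentially unless it vanishes. Hence the components of this type contribute at most one sheet of $L\to\C$ in total.

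\emph{Third type.} We claim that $|1+xy|<1/2$ when $|x|>R+4$. Otherwise, take a point $(x_0,y_0)$ where this fails and put $Y=x_0y$. Move $Y$ from $x_0y_0$ along the straight ray directed away from $-1$, until $|Y|=|x_0|^2/5$. This segment has length at most $\frac3{10}|x_0|^2$, and $|Y|\le3|1+Y|$ on it. Along the orbit,
\[
 \frac{dx}{dY}=\frac{Y}{x_0^2}\Big(1+Y+Y\Big(\frac{x-x_0}{x_0}+\frac Y{x_0^2}\Big)\Big)^{-1}.
\]
As long as $|x-x_0|\le4$, the innermost parenthesis has modulus at most $0.22$, and therefore $|dx/dY|\le9/|x_0|^2$. So the whole segment lifts to $L$, with $|x-x_0|\le 2.7$. The lift stays in the same component and ends at a point with $|\eta|>1/10$. This proves the claim.

Now take two solutions of the third type along the negative real axis. The claim gives $\re\frac1{y_1y_2}\ge\frac29x^2$ and $y_1-y_2\to0$. By \eqref{E:diff}, $|y_1-y_2|$ is non-decreasing as $x\to-\infty$, so $y_1=y_2$. This type also contributes at most one sheet.

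Therefore $x:L\to\C$ is a branched covering of degree one or two. If the degree is one, then $y$ is an entire function of $x$ without zeros, and $|y|$ is comparable to $|x|$ or to $1/|x|$ at infinity. No such function exists. If the degree is two, then the product of the two values of $y$ is entire, bounded, and non-zero near infinity. It is thus a non-zero constant. So $y$ has no zeros and $L$ is a connected unramified double covering of $\C$, which is absurd.
\end{proof}

\subsection{Two holonomy maps}
Let $\gamma_1$ and $\gamma_0$ be the positively oriented circles of radius $1/2$ centered at $-1$ and $0$ respectively, both based at $-1/2$. Let $f$ and $g$ be the corresponding holonomy maps of \eqref{E:eta}. They are defined for large $|x|$ on the transversal $\{\eta=-1/2\}$.

\begin{lemma}\label{L:fg}
Let $F(x)=(x-\log x)/(2\pi i)$. Then
\[
 F(f(x))=F(x)+1+O(x^{-2})\qquad\text{and}\qquad g(x)=x-2\pi i\,x^{-2}+O(x^{-3}).
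\]
\end{lemma}
\begin{proof}
Along a solution of \eqref{E:eta},
\[
 \frac d{d\eta}\big(x-\log x-\log(1+\eta)\big)=-\frac1{x(1+\eta)^2}+O(x^{-2}).
\]
Replacing $x$ by its initial value changes the right-hand side by $O(x^{-2})$. The form $d\eta/(1+\eta)^2$ has no periods, and the first formula follows.

For the second, let $\tilde x(\eta)$ solve $d\tilde x/d\eta=(1+\eta-\eta/\tilde x)^{-1}$ with the same initial value. It is holomorphic on the disc $|\eta|\le1/2$, and so returns to its initial value along $\gamma_0$. The difference $\delta=x-\tilde x$ satisfies
\[
 \frac{d\delta}{d\eta}=-\frac{1}{x^2\eta(1+\eta)^2}+O(x^{-3})+O(x^{-2})\,\delta .
\]
Hence $\delta=O(x^{-2})$ along $\gamma_0$, and the residue at $\eta=0$ gives the result.
\end{proof}

On an upper half-plane $\{\im x>C\}$ with $C$ large, the function $F$ is injective and its image contains a right half-plane. Apply Lemma \ref{L:fatou} with $X$ a point and $\kappa=1$. We obtain a right half-plane $H$ and an injective map $T\mapsto x(T)$ on $H$, whose image contains an upper half-plane, such that
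\[
f(x(T))=x(T+1),\qquad F(x(T))=T+O(1/T).
\]
In particular,
\begin{equation}\label{E:xT}
 x(T)=2\pi iT+\log(2\pi iT)+o(1),\qquad x'(T)=2\pi i+O(1/T).
\end{equation}
We will shrink $H$ when needed. Let $\mathcal T=\{\eta=-1/2,\ x\in x(H)\}\times\C^m$. This is a transversal to $v$, and we also write $f$ and $g$ for the holonomy maps of $v$ on it.

\begin{lemma}\label{L:model}
There are coordinates $(T,W)\in H\times\C^m$ on $\mathcal T$ in which
\[
 f(T,W)=(T+1,W),\qquad g(T,W)=(T+\varepsilon(T),\,W+B(T)).
\]
As $t=\re T\to\infty$ with $\im T$ bounded, we have
\begin{align}
 \varepsilon(T)&=(2\pi t)^{-2}(1+o(1)),\label{E:eps}\\
 \im\varepsilon'(T)&=-\frac{3\log t}{4\pi^3t^4}+O(t^{-4}),\label{E:epsprime}\\
 B_j(T)&=\beta_j\,e^{-2\pi i\theta_jT}\,t^{-1-\theta_j}(1+o(1)),\qquad \beta_j\neq0.\label{E:B}
\end{align}
\end{lemma}
\begin{proof}
Lemma \ref{L:fg} and \eqref{E:xT} give $\varepsilon(T)=-x(T)^{-2}+O(T^{-3})$ on $H$, and \eqref{E:eps} follows. Cauchy's estimate on the disc of center $T$ and radius $t/2$ gives $\varepsilon'(T)=4\pi i\,x(T)^{-3}+O(t^{-4})$. When $\im T$ is bounded,
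\[
 x(T)=2\pi it\Big(1-\frac{i\log t}{2\pi t}+O(1/t)\Big).
\]
Therefore
\[
 \varepsilon'(T)=-\frac1{2\pi^2t^3}\Big(1+\frac{3i\log t}{2\pi t}+O(1/t)\Big),
\]
which proves \eqref{E:epsprime}.

Put $w_j=e^{-\theta_jx}z_j$. Then $v(w_j)=e^{-\theta_jx}$, so $dw_j=e^{-\theta_jx}\,dx/(x\eta)$ along the orbits. By \eqref{E:transport}, the increment of $w_j$ along a loop $\gamma$ based at $-1/2$, with initial value $x$, is
\[
 \frac{e^{-\theta_jx}}{x}\Big(\int_\gamma\frac{(2+2\eta)^{-\theta_j}\,d\eta}{\eta(1+\eta)}+O(1/x)\Big).
\]
For $\gamma_0$ the integral equals $2\pi i\,2^{-\theta_j}\ne0$. Moreover, by \eqref{E:xT},
\[
e^{-\theta_jx(T)}=e^{-2\pi i\theta_jT}(2\pi iT)^{-\theta_j}(1+o(1)).
\]
So the increment along $\gamma_0$ has the form \eqref{E:B}. The increment $A_j(T)$ along $\gamma_1$ is $O(t^{-1-\theta_j})$ when $\im T$ is bounded.

Since $\theta_j>0$, the series $S_j(T)=\sum_{k\ge0}A_j(T+k)$ defines a holomorphic function on $H$. Both $S_j$ and $S_j'$ are $O(t^{-\theta_j})$ when $\im T$ is bounded. The function $W_j=w_j+S_j(T)$ is invariant by $f$. Its increment under $g$ differs from that of $w_j$ by $S_j(T+\varepsilon)-S_j(T)=O(t^{-2-\theta_j})$. This proves \eqref{E:B}.
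\end{proof}

\subsection{Invariant subsets of the transversal}

\begin{prop}\label{P:localA}
A closed or measurable subset $Z$ of $H\times\C^m$ which is preserved by $f^{\pm1}$ and $g^{\pm1}$, wherever these are defined, is trivial.
\end{prop}
\begin{proof}
We argue by induction on $m$. In both the initial case and the inductive step we apply Lemma \ref{L:limit} to the maps $f^{-k}g^{\ell}f^k$, with $k\to\infty$ and $\ell$ depending on $k$. Fix $\tau\ge0$.

Let $m=0$ and take $\ell=\lfloor\tau(2\pi k)^2\rfloor$. For $T$ in a compact set, \eqref{E:eps} shows by induction that the first $\ell$ iterates of $T+k$ under $g$ stay at bounded distance from $k$. Each step equals $(2\pi k)^{-2}(1+o(1))$. Hence $f^{-k}g^\ell f^k$ converges to $T\mapsto T+\tau$. Using $f^{-1}$ as well, we see that all real translations preserve $Z$.

The conjugates of these translations by $g$ also preserve $Z$. They form the local flow of the real vector field with direction $1/(1+\varepsilon'(T))$. Let $M>0$. By \eqref{E:epsprime}, this direction is not real on a half-strip $\{\re T>C_M,\ |\im T|<M\}$. By Lemma \ref{L:flows}, $Z$ is trivial on this half-strip. By translation it is trivial on $H\cap\{|\im T|<M\}$. Since $M$ is arbitrary, $Z$ is trivial on $H$.

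Let $m\ge1$ and take $\ell=\lfloor\tau k^{1+\theta_1}\rfloor$. On compact sets, $f^{-k}g^\ell f^k$ moves
\begin{itemize}
\item $T$ by $O(k^{\theta_1-1})$, which tends to zero;
\item $W_j$, for $j\ge2$, by $O(k^{\theta_1-\theta_j})$, which tends to zero;
\item $W_1$ by $\tau\beta_1e^{-2\pi i\theta_1k}e^{-2\pi i\theta_1T}+o(1)$.
\end{itemize}
The limit points of the sequence $e^{-2\pi i\theta_1k}$ form a closed subgroup of the circle. It has at least three elements because $0<\theta_1<1/2$, so its elements generate $\C$ as a convex cone. Taking limits along subsequences and composing, we find that $Z$ is preserved by
\[
 (T,W_1,W_2,\dots,W_m)\longmapsto(T,\,W_1+\mu e^{-2\pi i\theta_1T},\,W_2,\dots,W_m)
\]
for every $\mu\in\C$.

Thus $Z$ is the preimage of a subset $Z'$ of $H\times\C^{m-1}$ under the projection which forgets $W_1$, up to measure zero in the measurable case. The set $Z'$ is preserved by the maps $f^{\pm1},g^{\pm1}$ attached to $\theta_2,\dots,\theta_m$. It is trivial by induction.
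\end{proof}

\section{Products with an affine variety}\label{S:prod}

Let $X\subset\C^\nu$ be a connected smooth affine variety of dimension $d\ge1$. The new difficulty is that an orbit may escape to infinity in $X$ while its projection to $\C^2$ stays bounded. To control this we use vector fields with poles along the boundary of $X$.

\subsection{Vector fields transverse to the boundary}
There is a smooth projective compactification $\overline X$ of $X$ and an ample effective divisor $D$ such that the support $|D|$ equals $\overline X\setminus X$ and has smooth irreducible components. To obtain it, take a log resolution \cite{Hi} of the closure of $X$ in $\Pj^\nu$, by blow-ups with centers over the hyperplane at infinity. Let $D$ be a large multiple of the pull-back of this hyperplane minus a suitable exceptional divisor.

Replacing $D$ by a multiple, we assume that the space
\[
 \W=H^0(\overline X,T_{\overline X}(D))
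\]
generates the $d$-jets of $T_{\overline X}(D)$ at every point. An element $w\in\W$ is a regular vector field on $X$. Locally on $\overline X$ we write $w=\tilde w/s$, where $s$ is an equation of $D$ and $\tilde w$ is holomorphic.

Call $w$ \emph{transverse} if, for every local equation $\rho$ of an irreducible component of $|D|$, the functions
\[
\rho,\ \tilde w(\rho),\ \dots,\ \tilde w^d(\rho)
\]
have no common zero. This does not depend on the choice of $s$ and $\rho$. If $w$ is transverse, then $\tilde w$ has no zeros on $|D|$ and no germ of integral curve inside $|D|$.

\begin{lemma}\label{L:transverse}
The transverse elements form a non-empty Zariski open subset of $\W$.
\end{lemma}
\begin{proof}
Openness follows from the properness of $|D|$. Fix a point $q$ on a component $\{\rho=0\}$ of $|D|$, and consider the conditions $\tilde w^j(\rho)(q)=0$, $1\le j\le d$, on the jet of $\tilde w$ at $q$.

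The jets with $\tilde w(q)=0$ have codimension $d$. Among the other jets, the first condition has codimension one. For $j\ge2$, once the terms of lower order are fixed, the $j$-th condition is a non-trivial affine condition on the terms of order $j-1$ of $\tilde w(\rho)$. So the $d$ conditions define a set of codimension $d$. Since $\dim|D|=d-1$, a general element of $\W$ satisfies them at no point.
\end{proof}

\subsection{The vector field}
Fix an even integer $N\ge8$ with $N/2-1\ge2\dim_\C\W$. Let $p(y)=y^N-1$, and let $\mu_N$ be its set of roots. By Lagrange interpolation there is a polynomial map $w:\C\to\W$ such that
\begin{enumerate}
\item[(a)] $w(1)=0$;
\item[(b)] $w(-1)$ is transverse;
\item[(c)] the elements $\zeta\,(w(\zeta)-w(-\zeta))$, $\zeta\in\mu_N$, span $\W$ over $\R$.
\end{enumerate}
In this section we consider the vector fields
\begin{equation}\label{E:vB}
 v_0=\dd x+\big(1+x^Np(y)\big)\dd y\quad\text{on }\C^2,\qquad v=v_0+w(y)\quad\text{on }\C^2\times X .
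\end{equation}
Neither has zeros. We write $\xi$ for a point of $X$. Along the orbits of $v$,
\begin{equation}\label{E:dy}
 \frac{dx}{dy}=\frac1{1+x^Np(y)},\qquad\frac{d\xi}{dy}=\frac{w(y)(\xi)}{1+x^Np(y)} .
\end{equation}

Consider paths of bounded length in a compact subset of $\C\setminus\mu_N$. If $|x|$ is large and $\xi$ lies in a given compact subset of $X$, then the solutions of \eqref{E:dy} exist along these paths, and both $x$ and $\xi$ move by $O(x^{-N})$. We refer to this operation as \emph{transport}.

\subsection{Orbits in the plane}

\begin{lemma}\label{L:plane}
Let $y_0\in\C\setminus\mu_N$. Every orbit $L$ of $v_0$ contains points with $y=y_0$ and $|x|$ arbitrarily large.
\end{lemma}
\begin{proof}
In the coordinate $u=1/y$ the foliation is generated by
\[
u^{N-2}\dd x-\big(u^N+x^N(1-u^N)\big)\dd u .
\]
So it has no singularities on $\C^*\times\Pj^1$ and is transverse to $\{y=\infty\}$ there. By Lemma \ref{L:lift}, $x$ is unbounded on $L$.

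Suppose that the statement is false. A point with $|y|\ge2$ and $|x|$ large can be moved along its orbit, radially in $y$, to a point with $|y|=2$. This changes $x$ by $O(x^{-N})$, because $1/p$ is integrable at infinity. Combining this with transport, we obtain the following: for every small $\delta>0$ there is $R$ such that $y$ is within $\delta$ of $\mu_N$ at all points of $L\cap\{|x|>R\}$.

Take a connected component of this non-empty set. On it $|y-\zeta|<\delta$ for a single $\zeta\in\mu_N$. Being bounded, the solution $y(x)$ continues along all paths in $\{|x|>R\}$. Two of its branches satisfy
\[
 \frac d{dx}(y_1-y_2)=x^N\big(p'(\zeta)+O(\delta)\big)(y_1-y_2).
\]
Along a ray where $p'(\zeta)x^{N+1}>0$, their difference is unbounded unless it vanishes. Hence $y$ is single-valued, and so holomorphic at $x=\infty$. The equation forces $y(\infty)=\zeta$. It is invariant under $(x,y)\mapsto(\zeta'x,\zeta'y)$ for $\zeta'\in\mu_N$, and $N$ is even. We may therefore assume that $\zeta=-1$.

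Put $r=1/x$ and $\varphi=1-y^N=\sum_{k\ge1}\varphi_kr^k$. Then $y=-1+G(\varphi)$, where the series
\[
G(\varphi)=1-(1-\varphi)^{1/N}=\varphi/N+\cdots
\]
has non-negative coefficients. The equation becomes
\[
 \varphi=r^N+r^{N+2}\frac d{dr}G(\varphi).
\]
By induction all the $\varphi_k$ are non-negative, $\varphi_N=1$, and $\varphi_{k+N+1}\ge k\varphi_k/N$. Thus the series $\varphi$ diverges, a contradiction.
\end{proof}

\subsection{Returning from the boundary}

\begin{prop}\label{P:reachB}
Every orbit $\Orb$ of $v$ contains a sequence of points with $y=0$, with $x\to\infty$, and with $\xi$ in a compact subset of $X$.
\end{prop}
\begin{proof}
Let $L$ be the orbit of $v_0$ containing the projection of $\Orb$. It is a Riemann surface on which $x$ is a local coordinate and $y$ is non-constant.

\emph{Step 1: compactification.} By (b) and Lemma \ref{L:transverse}, $w(y)$ is transverse for all but finitely many $y$. Let $L^\circ\subset L$ be the set of points where it is transverse. Its complement is discrete, so $L^\circ$ is connected.

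The vector fields $s\dd x+\tilde w(y)$ define a foliation without singularities on $L^\circ\times\overline X$. The function $x$ is constant on a leaf if and only if the leaf lies in $L^\circ\times|D|$, and transversality excludes this. So Lemma \ref{L:lift} applies, and every leaf meets $L^\circ\times|D|$ in a discrete set.

Let $\overline\Orb$ be the leaf through a point of $\Orb$ above $L^\circ$. Then $\overline\Orb$ projects onto $L^\circ$. The set $\overline\Orb\cap(L^\circ\times X)$ is connected, and hence contained in $\Orb$.

\emph{Step 2: regions of $L$ where $y$ is almost constant.} Fix a small $\delta>0$. By Lemma \ref{L:plane}, $L$ contains points $(x_k,-1+\delta)$ with $x_k\to\infty$. Near $x_k$ we use the coordinate
\[
 \sigma=\frac{x^{N+1}-x_k^{N+1}}{(N+1)|x_k|^N},\qquad|\sigma|\le2 .
\]
After passing to a subsequence, $dx/d\sigma=|x_k|^N/x^N$ converges uniformly to a constant $\omega$ of modulus one. Along $L$ we have
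\begin{equation}\label{E:sigma}
 \frac{dy}{d\sigma}=|x_k|^N\big(p(y)+x^{-N}\big),
\end{equation}
and $p(y)=-N(y+1)(1+O(\delta))$ for $|y+1|\le\delta$.

Let $y=-1+\delta e^{i\phi}$ turn repeatedly around $-1$, in both directions. Then $\sigma$ describes a curve $\Gamma_k$ through $0$, with
\[
 \frac{d\sigma}{d\phi}=-\frac iN|x_k|^{-N}\big(1+O(\delta)+o(1)\big).
\]
In particular $\im\sigma$ is strictly monotone on $\Gamma_k$. By the residue theorem, a full turn changes $\sigma$ by
\[
|x_k|^{-N}\Big(-\frac{2\pi i}N+O(|x_k|^{-N})\Big).
\]
We stop at $\im\sigma=\pm1$, which takes $O(|x_k|^N)$ turns. Thus $\Gamma_k$ is a graph over the segment $[-i,i]$, and $\re\sigma=O(|x_k|^{-N})$ on it.

Now move horizontally to the right from a point of $\Gamma_k$. While $|y+1|\le\delta$, Equation \eqref{E:sigma} gives
\[
 \frac{d|y+1|}{d\re\sigma}\le-\frac N2|x_k|^N|y+1|+2 .
\]
Hence, for large $k$, the solution $y$ extends holomorphically to the region
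\[
\Omega_k=\{\,|\im\sigma|<1,\ \re\sigma<1,\ \sigma\text{ to the right of }\Gamma_k\,\},
\]
and $|y+1|\le\delta$ there. We regard $\Omega_k$ as a subset of $L$. The same inequality shows that $y\to-1$ locally uniformly on the rectangle
\[
\Omega=\{0<\re\sigma<1,\ |\im\sigma|<1\}.
\]
In particular, each compact subset of $\Omega$ corresponds to a subset of $L^\circ$ when $k$ is large.

\emph{Step 3: the limit foliation.} Over compact subsets of $\Omega$, the generators $s\dd\sigma+\frac{dx}{d\sigma}\tilde w(y)$ of our foliation converge to
\[
s\dd\sigma+\omega\,\tilde w(-1).
\]
These vector fields define a foliation $\mathcal G$ on the whole of $\C\times\overline X$. By (b) and the argument of Step 1, Lemma \ref{L:lift} applies to $\mathcal G$, and its leaves meet $\C\times|D|$ in discrete sets.

By Step 1, $\overline\Orb$ has a point $(1/2,\xi_k)$ above the point $\sigma=1/2$ of $\Omega_k$. We may assume that $\xi_k\to\xi_\infty\in\overline X$. Lift the segment from $1/2$ to $0$ to the leaf of $\mathcal G$ through $(1/2,\xi_\infty)$. Near the endpoint of the lift, this leaf is a finite branched covering of a disc around $0$, and it meets $\C\times|D|$ at most at that endpoint. We can therefore modify the final part of the path. The result is a path in the leaf which ends at a point $(\sigma_*,\xi_*)$ with
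\[
 \re\sigma_*=0,\qquad|\im\sigma_*|<1,\qquad\xi_*\in X,
\]
and which lies above $\Omega$ except for its endpoint.

\emph{Step 4: conclusion.} Let $K\subset X$ be a compact neighborhood of $\xi_*$. The vector fields $\frac{dx}{d\sigma}w(y)$, for $|y+1|\le\delta$, are bounded on $K$ independently of $k$. So there are a neighborhood $V$ of $\xi_*$ and $\ell>0$ such that the solutions of $d\xi/d\sigma=\frac{dx}{d\sigma}w(y)(\xi)$ which start in $V$ stay in $K$ along paths of length at most $\ell$ in $\Omega_k\cup\Gamma_k$.

On the path of Step 3 choose a point $(\sigma',\xi')$ with $0<\re\sigma'<\ell$ and $\xi'\in V$. The part of the path leading to it lies above a compact subset of $\Omega$. By continuous dependence on parameters, $\overline\Orb$ contains points $(\sigma'_k,\xi'_k)$ above $\Omega_k$ which converge to $(\sigma',\xi')$. For large $k$ they belong to $\Orb$.

From these points, follow $\Orb$ horizontally to the left until $\Gamma_k$. The length of this path tends to $\re\sigma'<\ell$. We arrive at points of $\Orb$ with $|y+1|=\delta$, with $x\to\infty$, and with $\xi\in K$. It remains to transport them to $y=0$.
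\end{proof}

\subsection{Invariant subsets of the transversal}
The hypersurface $\{y=0\}$ is transverse to $v$ where $|x|>1$. For a loop $\gamma$ in $\C\setminus\mu_N$ based at $0$, let $h_\gamma$ be the holonomy map given by transport along $\gamma$. Put
\[
 c_\gamma=\int_\gamma\frac{dy}{p},\qquad e_\gamma=\int_\gamma\frac{dy}{p^2},\qquad w_\gamma=\int_\gamma w(y)\frac{dy}p\in\W .
\]
Expanding \eqref{E:dy} in powers of $x^{-N}$, we find that $h_\gamma$ produces the increments
\begin{equation}\label{E:increments}
\begin{aligned}
 \Delta x&=c_\gamma x^{-N}+O(x^{-2N}),\\
 \Delta\frac{x^{N+1}}{N+1}&=c_\gamma-e_\gamma x^{-N}+O(x^{-2N}),\\
 \Delta\xi&=x^{-N}w_\gamma(\xi)+O(x^{-2N}),
\end{aligned}
\end{equation}
uniformly for $\xi$ in compact subsets of $X$.

For $\zeta\in\mu_N$, let $\gamma_\zeta$ be a loop which winds once around $\zeta$ and not around the other roots. Then $c_{\gamma_\zeta}=2\pi i\zeta/N$ and $w_{\gamma_\zeta}=c_{\gamma_\zeta}w(\zeta)$.

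The functions $1/p$ and $1/p^2$ are even, so their residues at $\zeta$ and $-\zeta$ are opposite. For the \emph{paired loops} $\gamma=\gamma_\zeta\gamma_{-\zeta}$ we thus have
\begin{equation}\label{E:paired}
 c_\gamma=e_\gamma=0,\qquad w_\gamma=\frac{2\pi i}N\,\zeta\,\big(w(\zeta)-w(-\zeta)\big).
\end{equation}

\begin{prop}\label{P:localB}
For every compact $K\subset X$ there is $R$ with the following property. The trace on $\{y=0\}$ of any closed or measurable $v$-invariant set is trivial near every point $(x,\xi)$ with $|x|>R$ and $\xi\in K$.
\end{prop}
\begin{proof}
Denote the trace by $Z$. Let $f=h_{\gamma_1}$, $c=c_{\gamma_1}$, $e=e_{\gamma_1}$, and $\alpha=N/(N+1)$. Define
\[
 F(x)=\frac1c\Big(\frac{x^{N+1}}{N+1}+\frac ec\,x\Big).
\]
This function is an unramified covering between punctured neighborhoods of infinity, so it serves as a local coordinate. Note that $|x|^{-N}$ is comparable to $|F|^{-\alpha}$. By \eqref{E:increments} and (a),
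\[
 f(F,\xi)=(F+1,\xi)+O(|F|^{-2\alpha}),\qquad 2\alpha>1 .
\]

Choose a connected open set $U$ with $K\subset U\Subset X$, and take a point with $|x|>R$ and $\xi\in K$. Replacing $(F,f)$ by $(-F,f^{-1})$ if necessary, assume that $\re F(x)\ge0$. For $R$ large, the errors along the forward $f$-orbit of this point have an arbitrarily small sum. So this orbit is defined for all times, $\re F\to\infty$ along it, and $\xi$ stays in a compact subset of $U$.

Take the branch of $F^{-1}$, defined on a right half-plane, whose image contains the tail of the orbit. Lemma \ref{L:fatou} with $\kappa=2\alpha-1$ provides coordinates $(T,\xi)\in H\times U$, where $H$ is a right half-plane, in which $f(T,\xi)=(T+1,\xi)$. The orbit enters this chart, so it suffices to prove that $Z$ is trivial on $H\times U$.

For any loop $\gamma$ we have, in these coordinates,
\[
h_\gamma(T,\xi)=(T\pm c_\gamma/c,\ \xi)+o(1)\qquad\text{as }\re T\to\infty .
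\]
Hence $f^{-k}h_\gamma f^k$ converges to the translation of $T$ by $\pm c_\gamma/c$. The numbers $c_\gamma/c$ form the ring $\mathbb Z[\mu_N]$, which is dense in $\C$ because $N\ge8$. By Lemma \ref{L:limit}, all translations of $T$ preserve $Z$ wherever they are defined.

Now let $\gamma$ be a paired loop or its inverse. The differential of our change of coordinates tends to the identity at infinity. So \eqref{E:increments} and \eqref{E:paired} give, uniformly on compact subsets of $H\times U$,
\[
 f^{-k}h_\gamma f^k(T,\xi)=\big(T,\ \xi+\lambda k^{-\alpha}w_\gamma(\xi)\big)+o(k^{-\alpha}),
\]
where $\lambda\neq0$ is the limit of $x^{-N}T^{\alpha}$ in the chart. Iterate this map $\lfloor\tau k^\alpha\rfloor$ times, for a small $\tau\ge0$. By the convergence of Euler's polygonal method, the iterates converge to the time-$\tau$ map of the vector field $\lambda w_\gamma$. By Lemma \ref{L:limit}, the real local flows of all the $\lambda w_\gamma$ preserve $Z$.

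By (c) and \eqref{E:paired}, the $\lambda w_\gamma$ span $\W$ over $\R$. They therefore span the real tangent space of $X$ at every point. Together with the translations of $T$, they satisfy the assumption of Lemma \ref{L:flows} on $H\times U$.
\end{proof}

\section{Proofs of the main results}\label{S:proofs}

The closure of an orbit is a non-empty closed invariant set. Thus, to prove that a vector field is minimal and ergodic, it is enough to show that every closed or measurable invariant set $Z$ is trivial.

\subsection{Proof of Theorem \ref{T:A}}
By Lemma \ref{L:model} and Proposition \ref{P:localA}, the trace of $Z$ on $\mathcal T$ is trivial. The vector field has real coefficients, so complex conjugation permutes its orbits. Hence the trace of $Z$ on the conjugate transversal $\overline{\mathcal T}$ is trivial too.

By Proposition \ref{P:reachA}, every orbit contains points with $\eta=-1/2$ and $|x|$ arbitrarily large. Recall that $f(x)=x+2\pi i+O(1/x)$ and that $x(H)$ contains an upper half-plane. So if $\im x\ge0$, a bounded number of iterations of $f$ brings such a point into $\mathcal T$. By conjugation, if $\im x\le0$ the orbit meets $\overline{\mathcal T}$. We conclude with Lemma \ref{L:global}. \qed

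\subsection{Proof of Theorem \ref{T:B}}
If $X$ is a point, use Theorem \ref{T:A}. Otherwise take the vector field $v$ of \eqref{E:vB}. By Propositions \ref{P:reachB} and \ref{P:localB}, every orbit meets $\{y=0,\ |x|>1\}$ at a point near which the trace of $Z$ is trivial. Lemma \ref{L:global} applies. \qed

\subsection{Proof of Corollary \ref{C:C}}
For the first assertion, take the products of $\C^{r-1}$ with the orbits of the vector field of Theorem \ref{T:A} on $\C^{n-r+1}$.

For the second, let $\pi:M\to\C^n$ be \'etale with $M$ connected. Lift the vector field $v$ of Theorem \ref{T:A} to $M$, and let $Z\subset M$ be closed, invariant and non-empty. Choose a non-empty Zariski open set $U\subset\C^n$ over which $\pi$ is a finite covering. Each orbit of $v$ is dense, so it meets $\C^n\setminus U$ in a discrete subset of the orbit. It follows that $v|_U$ is minimal, and that every orbit in $M$ meets $\pi^{-1}(U)$.

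The function $q\mapsto\#(Z\cap\pi^{-1}(q))$ on $U$ is upper semi-continuous and constant on orbits. Since all orbits are dense, it is constant. As $Z$ is closed, this implies that $Z\cap\pi^{-1}(U)$ is open. The set $\pi^{-1}(U)$ is connected and dense in $M$, so $Z=M$. \qed

\subsection{Some open problems}
Our construction uses both coordinates of the factor $\C^2$. One of them tends to infinity along every orbit, and the other carries the loops. We do not know whether this factor can be dispensed with.

\begin{problem}
Let $X$ be a connected smooth affine variety of dimension at least two which carries an algebraic vector field without zeros. Does it carry a minimal one? Is this true at least when $X$ is the product of $\C$ and another variety?
\end{problem}

The vector fields constructed here were not required to preserve a volume form. On $\C^2$, a polynomial vector field with zero divergence has a polynomial first integral, and cannot be minimal.

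\begin{problem}
Is there a minimal polynomial vector field with zero divergence on $\C^n$ for some $n\ge3$?
\end{problem}

\end{document}
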